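# LAGRANGIAN AREA MINIMIZERS IN LARGE HOMOLOGY CLASSES

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper computes, to leading order, the least area of a lagrangian cycle in a large homology class, and compares it with the area of the minimal lagrangians in that class. On a closed symplectic manifold with rational symplectic class, in any dimension, we show that the least lagrangian area is asymptotic to the value of a convex problem. It is therefore computed by closed forms that are at most one on lagrangian planes (Theorem 7.1). We then show that, on two large families of Kähler–Einstein manifolds, lagrangian area minimizers fail to be minimal in a positive proportion of all lagrangian homology classes. In these classes every minimal lagrangian exceeds the least lagrangian area by a fixed factor (Theorem 7.2). The first family consists of the products of $n\ge 2$ closed hyperbolic surfaces, two of which have no common finite cover. The second contains almost every Ricci-flat K3 surface with a given rational Kähler class.

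Schoen and Wolfson [SW] proposed to construct minimal and special lagrangians by minimizing area among lagrangian cycles. In a Kähler–Einstein surface a minimizer that is a branched immersion is minimal, but their regularity theory also allows conical points, whose Maslov indices add up to a multiple of $c_1(\alpha)$. They asked whether such points are absent when $c_1(\alpha)=0$, as is always the case for a lagrangian class $\alpha$ in a Kähler–Einstein surface. Wolfson [W], using work with Micallef [MW], gave a negative answer for a specially constructed metric and class on a K3 surface. The local theory has since advanced considerably [PR], [O], and all the stable cones of [SW] are now known to minimize among discs [GLO]. We know of no earlier example of a singular minimizer in a Kähler–Einstein manifold of negative scalar curvature. That case looks the most favorable, since minimal lagrangians are then strictly stable, and for products of surfaces there are positive results in certain homotopy classes [Sc], [La], [Le].

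The failure we find is not caused by a shortage of minimal lagrangians. On our K3 surfaces every lagrangian class is a sum of special lagrangian classes (compare [LLS]). In a product of two hyperbolic surfaces of equal genus, the lagrangian homology is generated by products of geodesics and the graph of a minimal lagrangian diffeomorphism.

The cones of [SW] do not minimize among nonorientable surfaces. For this reason Schoen and Wolfson suggested that lagrangian minimizers in $\mathbb Z_2$ homology classes should be minimal. We show that this also fails in negative scalar curvature, by an arbitrarily large factor (Theorem 7.3).

Theorem 7.1 is a lagrangian counterpart of a theorem of Federer [F]. The difficulty is that the errors made in approximating a real cycle by an integral one must be filled by lagrangian chains, and there is a period obstruction to doing so. We lift to a contact manifold and push all the errors into one finite complex by means of Whitney forms, so that they cancel exactly. The use of simplicial approximations for filling problems in the Heisenberg group follows Gromov [G] and Young [Y].

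For products of surfaces we exhibit a family of calibrated real cycles, and show by Ratner's theorem that a limit of minimal lagrangians cannot represent most of their classes. The passage from cycles to invariant measures goes back to Sullivan [Su], and Ratner's theorems were applied to minimal surfaces in [CMN]; see also [LMN] for minimal lagrangians in products. For K3 surfaces we lower the area where special lagrangians of different phases cross. Here we are guided by the unconstrained problem [Mo], [MW]. Suitable classes are found by mixing, in the manner of [EM].

We do not determine the structure of the singular set of a minimizing current, which is open even for surfaces [O]. We also do not treat products of commensurable surfaces, or the exceptional null set of K3 surfaces.

## 2. Preliminaries

Throughout, $N$ is a closed $2n$-manifold with symplectic form $\omega$, compatible metric $g$ and almost complex structure $J$. We assume that $[\omega]$ is a real multiple of an integral class. We use the word area, and the letter $A$, for $n$-dimensional volume.

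A *lagrangian chain* is a finite sum $c=\sum c_i\sigma_i$ of Lipschitz $n$-simplices with $\sigma_i^*\omega=0$ almost everywhere. Its area is $A(c)=\sum|c_i|A(\sigma_i)$. Let $\Lambda\subset H_n(N;\mathbb Z)$ be the group of classes of lagrangian cycles with integer coefficients, and let $V$ be its span in $H_n(N;\mathbb R)$. When $n=2$, $\Lambda$ is the kernel of $[\omega]$ [SW, Proposition 2.1]. For $\alpha\in\Lambda$ let $\operatorname{Larea}(\alpha)$ be the infimum of the areas of the integral lagrangian cycles in $\alpha$. This function is subadditive, and we set
$$\|\alpha\|=\lim_{k\to\infty}\frac{\operatorname{Larea}(k\alpha)}{k}.$$
This extends to a seminorm on $V$. Pairing with closed forms shows that it is a norm.

**Lemma 2.1.** *If $c$ is a lagrangian cycle with real coefficients, then $[c]\in V$ and $\|[c]\|\le A(c)$. Moreover $\operatorname{Larea}(\alpha)/\|\alpha\|\to1$ as $\|\alpha\|\to\infty$ in $\Lambda$.*

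*Proof.* The cycles made from a fixed finite set of simplices form a rational subspace. So $c$ is a limit of rational cycles, which gives the first statement.

Given $\varepsilon>0$, choose finitely many $\beta_j\in\Lambda$ with $\operatorname{Larea}(\beta_j)\le(1+\varepsilon)\|\beta_j\|$ whose directions are $\varepsilon$-dense in the unit sphere. Every $\alpha\in\Lambda$ can be written as $k\beta_j+\rho$ with $k\ge0$ and $\|\rho\|\le\varepsilon\|\alpha\|+C_\varepsilon$. Since $\Lambda$ is finitely generated, $\operatorname{Larea}(\rho)\le C(\|\rho\|+1)$. The second statement follows. □

Let $\mathcal P\subset\bigwedge^nTN$ be the subbundle spanned by the simple lagrangian $n$-vectors. Let $|\cdot|_L$ be the norm on $\mathcal P$ whose unit ball is the convex hull of the unit simple lagrangian $n$-vectors. A *lagrangian current* is a current $T=\xi\mu$, where $\mu$ is a finite measure on $N$ and $\xi$ is a $\mu$-integrable section of $\mathcal P$. We set
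$$\mathbf M(T)=\int|\xi|_L\,d\mu .$$

Suppose $n=2$, and write $\xi=\xi^++\xi^-$ for the self-dual and anti-self-dual parts. The unit simple 2-vectors are those with $|\xi^+|=|\xi^-|=1/\sqrt2$. The lagrangian ones have $\xi^+\perp\omega$, so they form the product of a circle and a sphere. Hence $\mathcal P=\omega^\perp$ and
$$|\xi|_L=\sqrt2\,\max\{|\xi^+|,|\xi^-|\}.\tag{2.1}$$

Let $D$ be an upper semicontinuous function on $\mathcal P$ that is convex and positively homogeneous on each fiber, with $|D(\xi)|\le|\xi|_L$. We write $D(T)=\int D(\xi)\,d\mu$.

**Lemma 2.2.** *For every closed lagrangian current $T$ there are smooth closed lagrangian currents $T_j$, homologous to $T$, with $\limsup D(T_j)\le D(T)$.*

*Proof.* Choose hamiltonian vector fields $X_1,\dots,X_m$ spanning $TN$, and let $\Phi_t$ be the time one flow of $\sum t_iX_i$. For each $x$ the map $t\mapsto\Phi_t(x)$ is a submersion near $0\in\mathbb R^m$. If $\rho_j$ is a sequence of mollifiers on $\mathbb R^m$, the currents
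$$T_j=\int\Phi_{t*}T\,\rho_j(t)\,dt$$
are therefore smooth. They are closed, lagrangian and homologous to $T$. Convexity gives $D(T_j)\le\int D(\Phi_{t*}T)\rho_j\,dt$, and Fatou's lemma gives $\limsup_{t\to0}D(\Phi_{t*}T)\le D(T)$. □

We allow minimal lagrangians to be disconnected and singular. By a *minimal lagrangian* we mean a proper lagrangian immersion $\ell:\Sigma\to N\setminus S$ of an oriented $n$-manifold such that:

1. $S$ is closed and $\mathcal H^{n-1}(S)=0$;
2. $\ell$ has finite area, and its varifold is stationary in all of $N$.

This includes all branched minimal lagrangian immersions of closed oriented surfaces.

Let $Y_K$ be the unit circle bundle in $\bigwedge^n_{\mathbb C}TN$. An oriented lagrangian plane $\zeta$ with orthonormal basis $e_1,\dots,e_n$ determines the point $e_1\wedge_{\mathbb C}\dots\wedge_{\mathbb C}e_n$ of $Y_K$, which we call its *phase*. If $N$ is Kähler, $Y_K$ has a natural connection. We then write $\tilde\zeta$ for the horizontal lift of $\zeta$ at its own phase.

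**Lemma 2.3.** *Let $\ell$ be a minimal lagrangian in a Kähler manifold, with unit tangent $n$-vector $\zeta$. Each component of $\Sigma$ defines a closed current in $N$. For every smooth $(n-1)$-form $\eta$ on $Y_K$,*
$$\int_\Sigma d\eta(\tilde\zeta)\,da=0.\tag{2.2}$$

*Proof.* Along a lagrangian immersion the covariant derivative of the phase is given by the mean curvature form [SW, (A.20)]. So the phase is a horizontal lift $\tilde\ell:\Sigma\to Y_K$, and the integral in (2.2) is $\int\tilde\ell^*d\eta$.

By monotonicity the area of $\ell$ in a ball of radius $r$ is at most $Cr^n$. Cover $S$ by balls with $\sum r_i^{n-1}$ small. We obtain cutoff functions $\chi_j$ that vanish near $S$, tend to $1$ off $S$, and satisfy $\int_\Sigma|d\chi_j|\to0$. Both assertions now follow from Stokes' theorem. □

Finally, let $\mathcal G$ be the set of nonzero $\alpha\in V$ such that $\alpha/\|\alpha\|$ is *not* a limit of classes $[\ell_k]/A(\ell_k)$ with $\ell_k$ minimal lagrangian. This is an open cone, which we call the *gap cone*.

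## 3. The Asymptotic Lagrangian Area

**Theorem 3.1.** *The class of every closed lagrangian current lies in $V$. For $\alpha\in V$,*
$$\|\alpha\|=\inf\{\mathbf M(T):\ T\text{ a closed lagrangian current},\ [T]=\alpha\}.$$

Let $\pi:Y\to N$ be a principal circle bundle with a connection form $\vartheta$ whose curvature is a nonzero constant multiple of $\omega$. Give the horizontal planes the metric of $N$, and let $d$ be the Carnot–Carathéodory distance on $Y$. A Lipschitz simplex $\sigma$ in $(Y,d)$ satisfies $\sigma^*\vartheta=0$, and hence $\sigma^*d\vartheta=0$. So Lipschitz $n$-chains in $(Y,d)$ project to lagrangian chains. By the area of such a chain we mean that of its projection. A smooth horizontal simplex whose derivative is bounded by $L$ is $L$-Lipschitz for $d$.

By Darboux's theorem, $(Y,d)$ is locally bilipschitz to the Heisenberg group of dimension $2n+1$. We need the following extension theorem [G], [WY].

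**Proposition 3.2.** *(Gromov, Wenger–Young) There are constants $L_0,C>0$ such that, for $k\le n-1$ and $L\le L_0$, every $L$-Lipschitz map $S^k\to(Y,d)$ extends to a $CL$-Lipschitz map of the ball.*

In this section $b>0$ is small, and $C$ denotes constants that depend only on $N$ and $Y$. Choose a maximal $b$-separated set $\{p_i\}$ in $(Y,d)$. Dilating and translating a fixed bump function in Heisenberg coordinates, we obtain a smooth partition of unity $\{\phi_i\}$ with the following properties. The support of $\phi_i$ lies within $Cb$ of $p_i$. Each ball of radius $b$ meets at most $C$ supports. On horizontal unit vectors, $|d\phi_i|\le C/b$.

Let $I=(i_0<\dots<i_k)$, $k\le n$, range over the multi-indices for which the supports have a common point. By Proposition 3.2 and induction on $k$, there are $Cb$-Lipschitz $k$-simplices $\Delta_I$ such that $\Delta_i=p_i$ and the faces of $\Delta_I$ are the $\Delta_{I\setminus i_j}$. Let
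$$w_I=k!\sum_j(-1)^j\phi_{i_j}\,d\phi_{i_0}\wedge\dots\wedge\widehat{d\phi_{i_j}}\wedge\dots\wedge d\phi_{i_k}$$
be the Whitney forms. To a $k$-current $R$ on $Y$ we associate the real singular chain
$$P(R)=\sum_IR(w_I)\,\Delta_I .$$
Whitney's identity $dw_I=\sum_iw_{iI}$ [Wh] says that $\partial P=P\partial$.

**Lemma 3.3.** *(a) If $R$ is an $n$-current of finite mass with horizontal $n$-vector, then $A(P(R))\le C\operatorname{mass}(R)$.*

*(b) Let $z$ be an $(n-1)$-cycle that is a signed sum of $m$ smooth horizontal simplices, each with derivative bounded by $b$. Then $z-P(z)=\partial H(z)$ for a real Lipschitz chain $H(z)$ with $A(H(z))\le Cmb^n$.*

*Proof.* In degree $k$, the forms $w_I$ are bounded by $Cb^{-k}$ on horizontal unit $k$-vectors, and their supports have bounded overlap. In degree $n$ we have $A(\Delta_I)\le Cb^n$. This gives (a).

For (b), call a real chain *small* if its simplices are $Cb$-Lipschitz, they lie in one ball of radius $Cb$, and the absolute values of its coefficients add up to at most $C$. Every small reduced cycle of dimension $k\le n-1$ bounds a small chain, with a larger constant. To see this, cone each face of each of its simplices to the center of the ball, in order of increasing dimension, using Proposition 3.2.

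Let $\sigma$ be a face of a simplex of $z$. The bounds on the $w_I$ show that $P(\sigma)$ is small. By induction on the dimension of $\sigma$, we can choose a small chain $H(\sigma)$ near $\sigma$ with
$$\partial H(\sigma)=\sigma-P(\sigma)-H(\partial\sigma),$$
since the right side is a small reduced cycle. Extend $H$ linearly. A small $n$-chain has area at most $Cb^n$, and (b) follows. □

*Proof of Theorem 3.1.* The infimum in the statement is a seminorm on $V$. It is at most $\operatorname{Larea}$ on $\Lambda$, and hence at most $\|\cdot\|$. It remains to show that $[T]\in V$ and $\|[T]\|\le\mathbf M(T)$ for every closed lagrangian current $T$. By Lemma 2.2 we may assume that $T$ is smooth. Fix $\varepsilon>0$.

For any lagrangian current $T'$, let $\tilde T'$ be its horizontal lift to $Y$, spread over each fiber with the invariant probability measure. We claim that $\tilde T$ is closed. It suffices to test $\partial\tilde T$ on invariant forms $\eta=\pi^*\eta_0+\vartheta\wedge\pi^*\eta_1$. Since $\omega\wedge\eta_1$ vanishes on $\mathcal P$, we have $\tilde T(d\eta)=T(d\eta_0)=0$, as claimed.

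We first approximate $\tilde T$ in mass by an integral of horizontal cubes. Use a fine partition of unity subordinate to Darboux charts, freeze the coefficients of $T$, and apply the definition of $|\cdot|_L$. This gives a finite sum $\sum_a\chi_a\zeta_a\,dx$ that differs from $T$ by less than $\varepsilon$ in mass and satisfies
$$\sum_a\int\chi_a|\zeta_a|\,dx<\mathbf M(T)+\varepsilon .$$
Here $\chi_a\ge0$ is continuous with compact support in a chart, and $\zeta_a$ is a constant simple lagrangian $n$-vector in that chart. Let $Q_a$ be a parallelepiped with $n$-vector $\zeta_a$. The current
$$\int r^{-n}\chi_a(x)\,[x+rQ_a]\,dx$$
is $\zeta_a\,dx$ times an average of translates of $\chi_a$. It therefore converges in mass to $\chi_a\zeta_a\,dx$ as $r\to0$.

Each $x+rQ_a$ is lagrangian and simply connected, so it has a circle of horizontal lifts. Fix $r$ small and average over these lifts. We obtain a compact family $\{Q_s\}$ of smooth horizontal cubes in $Y$, and a finite measure $\nu$, such that
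$$\tilde T=\int Q_s\,d\nu(s)+R,\qquad \operatorname{mass}(R)<\varepsilon,\qquad \int A(Q_s)\,d\nu<\mathbf M(T)+\varepsilon.\tag{3.1}$$
The $n$-vector of $R$ is horizontal.

Now take $b$ much smaller than $r$. Subdivide each $Q_s$ regularly into simplices with derivative bounded by $b$. Then $\partial Q_s$ consists of at most $C_\varepsilon b^{1-n}$ simplices. Lemma 3.3 gives chains $H_s$ with
$$\partial(Q_s-H_s)=P(\partial Q_s),\qquad A(H_s)\le C_\varepsilon b .$$
We choose $b$ so that $C_\varepsilon b\int d\nu<\varepsilon$.

Let $\psi_1,\dots,\psi_h$ be closed forms representing a basis of $H^n(N;\mathbb R)$. Consider the finitely many continuous functions of $s$
$$1,\qquad A(Q_s),\qquad \int_{Q_s}\pi^*\psi_l,\qquad \int_{\partial Q_s}w_I .$$
By Carathéodory's theorem there is a finite positive combination $\sum\nu_s\delta_s$ of point masses that gives each of them the same integral as $\nu$. Put
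$$c=\sum_s\nu_s(Q_s-H_s)+P(R).$$
This is a finite chain, and
$$\partial c=\sum_s\nu_sP(\partial Q_s)+P(\partial R)=P(\partial\tilde T)=0 .$$
So $\pi_*c$ is a real lagrangian cycle. By (3.1) and Lemma 3.3 its area is at most $\mathbf M(T)+C\varepsilon$, and its periods on the $\psi_l$ differ from those of $T$ by at most $C\varepsilon$. Apply Lemma 2.1 and let $\varepsilon\to0$. □

**Corollary 3.4.** *For $\alpha\in V$, $\|\alpha\|$ is the supremum of $\int_\alpha\psi$ over the smooth closed $n$-forms $\psi$ that are at most $1$ on every unit simple lagrangian $n$-vector.*

*Proof.* The supremum is clearly at most $\|\alpha\|$. Choose a closed form $\psi_0$ with $\psi_0(\alpha)=\|\alpha\|$ and $\psi_0\le\|\cdot\|$ on $V$. Regard $n$-forms as continuous sections of $\mathcal P^*$, normed by the supremum of the norm dual to $|\cdot|_L$. The dual of this space of sections consists of the lagrangian currents, and the annihilator of the exact forms consists of the closed ones. By the Hahn–Banach theorem and Theorem 3.1, the distance from $\psi_0$ to the exact forms is at most $1$. □

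## 4. Products of Hyperbolic Surfaces

Let $\Sigma_1,\dots,\Sigma_n$, $n\ge2$, be closed oriented surfaces of curvature $-1$, with area forms $\omega_j$. We assume that $\Sigma_1$ and $\Sigma_2$ are *incommensurable*: they have no isometric finite covers. It is convenient to reverse the complex structure of the second factor. The product $N$ is then Kähler–Einstein with
$$\omega=\omega_1-\omega_2+\omega_3+\dots+\omega_n .$$

We begin with $N_0=\Sigma_1\times\Sigma_2$. The form $\psi=\omega_1+\omega_2$ is parallel and anti-self-dual, with $|\psi|^2=2$ and comass $1$. The lagrangian planes $\tau$ with $\psi(\tau)=1$ are the graphs of the orientation preserving isometries $T\Sigma_1\to T\Sigma_2$. They form a circle bundle $E_0$ over $N_0$. The phase identifies $E_0$ with the bundle $Y_K$ of $N_0$, and this identification is parallel.

Let $G=PSL(2,\mathbb R)$. The product of the unit tangent bundles of $\Sigma_1$ and $\Sigma_2$ is
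$$M=\Gamma_1\backslash G\times\Gamma_2\backslash G .$$
The bundle $E_0$ is the quotient of $M$ by simultaneous rotation of the two vectors.

We use Ratner's theorem [R] in the following form. Let $\Gamma$ be a lattice in a connected Lie group, and let $H$ be a connected subgroup generated by unipotent one-parameter subgroups. Then every ergodic $H$-invariant probability measure on the quotient by $\Gamma$ is the invariant measure on a closed orbit of a closed connected subgroup containing $H$.

**Lemma 4.1.** *Let $\mu$ be a probability measure on $E_0$ such that $\int d\eta(\tilde\tau)\,d\mu(\tau)=0$ for all smooth 1-forms $\eta$ on $E_0$. Then $\mu$ is the image of Haar measure on $M$.*

*Proof.* Lift $\mu$ to a measure $\hat\mu$ on $M$ that is invariant under simultaneous rotation. Let $X_1$ be the vector field on $M$ that parallel transports each of the two unit vectors in its own direction. Let $X_2$ be the one that transports each in the positive perpendicular direction. These fields generate the diagonal action of $G$, and $X_1\wedge X_2$ projects to $2\tilde\tau$.

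Let $\vartheta^1,\vartheta^2,\vartheta^3$ be the canonical coframe of the first factor of $M$, with $\vartheta^3$ the connection form. The structure equations show that $d\vartheta^1$ and $d\vartheta^2$ vanish on $X_1\wedge X_2$. So for every smooth function $h$,
$$d(h\vartheta^2)(X_1,X_2)=X_1h,\qquad d(h\vartheta^1)(X_1,X_2)=-X_2h .$$
The averages of $h\vartheta^1$ and $h\vartheta^2$ under rotation descend to $E_0$, while $\hat\mu$ and $X_1\wedge X_2$ are rotation invariant. The hypothesis therefore gives $\int X_ih\,d\hat\mu=0$ for $i=1,2$. Thus $\hat\mu$ is invariant under the diagonal copy of $G$.

The only connected subgroups of $G\times G$ containing the diagonal are the diagonal and the whole group. An orbit of the diagonal with finite volume would give a common finite cover of $\Sigma_1$ and $\Sigma_2$. By Ratner's theorem, every ergodic component of $\hat\mu$ is Haar measure. □

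Let $\sigma\ne0$ be the real part of a holomorphic 2-form on $N_0$, scaled so that $|\sigma|\le\sqrt2$. It is harmonic, self-dual and pointwise orthogonal to $\omega$. The function $\sigma(\tau)$ has mean zero on every fiber of $E_0$.

**Lemma 4.2.** *There is a class $\alpha_0\in V(N_0)$ with $\|\alpha_0\|=\psi(\alpha_0)=1$ and $\sigma(\alpha_0)>0$.*

*Proof.* Identify forms with 2-vectors. Let $T=\frac12(\psi+\sigma)\mu_0$, where $\mu_0$ is the normalized volume measure. This lagrangian current is closed, since $\psi+\sigma$ is coclosed. By (2.1), $\mathbf M(T)=1$. Also $T(\psi)=1$ and $T(\sigma)=\frac12\int|\sigma|^2d\mu_0>0$. By Theorem 3.1 we may take $\alpha_0=[T]$. □

For $j\ge3$ choose a nonzero class in $H^1(\Sigma_j;\mathbb R)$. It has a continuous representative $\theta_j$ of least supremum norm; this is the existence of $C^1$ critical subsolutions, due to Fathi and Siconolfi [FS]. Normalize so that $\sup|\theta_j|=1$. By duality [F] there is a class $h_j\in H_1(\Sigma_j;\mathbb R)$ of stable length $1$ with $\theta_j(h_j)=1$. Put
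$$\Theta=\theta_3\wedge\dots\wedge\theta_n,\qquad\alpha=\alpha_0\times h_3\times\dots\times h_n .$$
When $n=2$ this means $\Theta=1$ and $\alpha=\alpha_0$.

**Proposition 4.3.** *The class $\alpha$ lies in the gap cone of $N$.*

*Proof.* The product of a lagrangian cycle in $N_0$ with 1-cycles in the other factors is lagrangian. Hence $\alpha\in V$ and $\|\alpha\|\le1$. The form $\psi\wedge\Theta$ has comass at most $1$ and takes the value $1$ on $\alpha$. So $\|\alpha\|=1$. Moreover $(\sigma\wedge\Theta)(\alpha)>0$.

Suppose that $[\ell_k]/A(\ell_k)\to\alpha$ for minimal lagrangians $\ell_k$. The tangent planes of $\ell_k$ define probability measures on the bundle of oriented lagrangian planes. Let $\mu$ be a subsequential limit. Then $\int(\psi\wedge\Theta)(\zeta)\,d\mu=1$. So $\mu$ is carried by the planes
$$\zeta=\tau\wedge\theta_3^\sharp\wedge\dots\wedge\theta_n^\sharp,\qquad\tau\in E_0,$$
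over points $x'\in\Sigma_3\times\dots\times\Sigma_n$ at which all $|\theta_j|=1$.

The identity (2.2) passes to the limit. Apply it to $\eta\wedge\Theta'$, where $\eta$ is a 1-form on $Y_K$ and $\Theta'$ is a product of smooth closed 1-forms approximating the $\theta_j$ uniformly. These 1-forms vanish on $\tau$, so we obtain
$$\int d\eta(\tilde\tau)\,d\mu=0 .$$
Multiplying $\eta$ by a smooth function of $x'$ multiplies the integrand by that function. Let $\eta$ range over a countable $C^1$-dense set. It follows that, for almost every $x'$, the conditional measure of $\mu$ over $x'$ satisfies the same identity for every $\eta$.

For fixed $x'$, the phase identifies $E_0$ with the restriction of $Y_K$ to $N_0\times\{x'\}$, preserving connections. By Lemma 4.1 almost every conditional measure is the image of Haar measure. Hence
$$(\sigma\wedge\Theta)(\alpha)=\int\sigma(\tau)\,d\mu=0,$$
a contradiction. □

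## 5. K3 Surfaces

Let $N$ be a K3 surface with a Ricci-flat Kähler metric, scaled so that $\int\omega^2=1$. We continue to assume that $[\omega]$ is a multiple of an integral class. Standard facts used below can be found in [H]. The lattice $\Lambda$ is even, has signature $(2,19)$, and contains two orthogonal unimodular hyperbolic planes. A *root* is an element of $\Lambda$ of square $-2$.

Let $\Omega$ be the holomorphic 2-form, normalized so that $\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega$ is a hyperkähler triple. Put $Z(\gamma)=\int_\gamma\Omega$. Identifying homology with cohomology, the real and imaginary parts of $[\Omega]$ are an orthonormal basis of a positive plane $\Pi\subset V$. Thus $|Z(\gamma)|$ is the length of the projection of $\gamma$ to $\Pi$.

We call $N$ *generic* if $Z(\gamma)$ and $Z(\gamma')$ are linearly independent over $\mathbb R$ whenever $\gamma,\gamma'\in\Lambda$ are. This excludes only a countable union of hypersurfaces in the space of positive planes $\Pi$.

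Let $J_\theta$ be the parallel complex structure with Kähler form $\operatorname{Re}(e^{-i\theta}\Omega)$. Its complex lines are the planes with $\zeta^+=\frac12\operatorname{Re}(e^{-i\theta}\Omega)$. Its holomorphic curves are the special lagrangians of phase $\theta$, and a curve in the class $\gamma$ has area $|Z(\gamma)|$. Its Picard lattice is $\{\gamma\in\Lambda: e^{-i\theta}Z(\gamma)\in\mathbb R\}$.

**Lemma 5.1.** *Let $N$ be generic.*

*(a) If $\ell$ is a minimal lagrangian, then $[\ell]=\sum\gamma_i$ and $A(\ell)=\sum|Z(\gamma_i)|$ for finitely many $\gamma_i\in\Lambda$ with $\gamma_i^2\ge-2$.*

*(b) Every nonzero $\gamma\in\Lambda$ with $\gamma^2\ge-2$ is represented by a $J_\theta$-holomorphic curve, where $\theta=\arg Z(\gamma)$.*

*(c) A root is represented by a smooth sphere. A primitive class of square zero is the fiber class of a $J_\theta$-holomorphic map $N\to\mathbb P^1$ with finitely many critical points.*

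*Proof.* Each component of a minimal lagrangian has constant phase, and it is a closed current by Lemma 2.3. By King's theorem [K], which says that closed positive rectifiable currents are holomorphic chains, it is a sum of irreducible $J_\theta$-holomorphic curves. These have square at least $-2$ by adjunction, and their areas are bounded below. This proves (a). Part (b) follows from the Riemann–Roch theorem.

In (c), genericity shows that the Picard lattice of $J_\theta$ is $\mathbb Z\gamma$. Every curve in the class $\gamma$ is therefore reduced and irreducible. If $\gamma^2=-2$, it is a smooth rational curve. If $\gamma^2=0$, Riemann–Roch gives a pencil, and its members are disjoint. The resulting map has reduced fibers, so its critical set is finite. □

Let $e\in\Lambda$ be primitive with $e^2=0$. Write its projection to $\Pi$ as $mp$, where $p$ is a unit vector and $m=|Z(e)|$. Let $u\in\Pi$ be a unit vector orthogonal to $p$, and put
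$$e^*=\frac pm-\frac e{2m^2}.$$
Then $e^*$ is null, $e\cdot e^*=1$, and $u$ is orthogonal to both. We call $(e^*,u)$ the *frame* of $\Pi$ relative to $e$; the sign of $u$ will not matter. For $\gamma\in V$ put
$$x=p\cdot\gamma,\qquad y=u\cdot\gamma,\qquad z=-\frac{e\cdot\gamma}{m},\qquad q=2xz+z^2=-2(e\cdot\gamma)(e^*\cdot\gamma).$$
Let $v$ be the component of $\gamma$ in the negative definite complement of $e,e^*,u$, and write $|v|^2=-v\cdot v$. Then
$$|Z(\gamma)|^2=x^2+y^2,\qquad\gamma^2=y^2-q-|v|^2.\tag{5.1}$$
For a root $\gamma$ with $e\cdot\gamma<0$ define
$$t(\gamma)=\frac{|Z(\gamma)|-x}{z}\ \ge0 .$$

Suppose $t(\gamma)\le t\le\frac12$. Squaring $|Z(\gamma)|\le x+tz$ gives $y^2\le tq-t(1-t)z^2$. By (5.1), $q+|v|^2=y^2+2$. Using the first inequality both for $t$ and for $\frac12$, we get
$$0\le q\le4,\qquad y^2\le4t,\qquad z^2\le8,\qquad|v|^2\le4.\tag{5.2}$$
Since $z\ge1/m$, the coordinate $x$ is bounded as well. So only finitely many roots have $t(\gamma)\le\frac12$.

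We call $e$ *good* if the minimum of $t$ is less than $\frac12$ and is attained at a root $\delta$ with $e\cdot\delta\le-2$.

**Lemma 5.2.** *The rays through good classes are dense among the null rays of $V$.*

*Proof.* We first find an open set of frames that force goodness. Let $e_0,f_0$ and $e_1,f_1$ be standard bases of two orthogonal hyperbolic planes in $\Lambda$. Put
$$\delta_0=-2f_0+e_1-f_1,\qquad e_0^*=\tfrac14e_0-\tfrac12\delta_0 .$$
Then $\delta_0$ is a root with $e_0\cdot\delta_0=-2$. The vector $e_0^*$ is null, with $e_0\cdot e_0^*=1$ and $e_0^*\cdot\delta_0=\frac12$.

Let $W$ be the real span of $e_0$ and $\delta_0$. Pairing with $f_1$ shows that every element of $W\cap\Lambda$ has even product with $e_0$. Choose a positive unit vector $u_0\in W^\perp$ that is orthogonal to no element of $\Lambda\setminus W$. In the frame $(e_0^*,u_0)$, the root $\delta_0$ has $q=2$ and $y=0$, while every root with $e_0\cdot\gamma=-1$ has $y\ne0$.

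Let $(e^*,u)$ range over the frames near $(e_0^*,u_0)$, with $e=e_0$ fixed. By (5.1), the roots with $e_0\cdot\gamma=-1$, $0\le q\le4$ and $y^2\le2$ belong to a fixed finite set. Hence there are $\varepsilon\in(0,\frac12)$ and a neighborhood $\mathcal O$ of $(e_0^*,u_0)$ on which these roots have $y^2>4\varepsilon$, while $\delta_0$ has $q>\frac32$ and $y^2<\varepsilon$.

Suppose that a positive plane has its frame in $\mathcal O$ and has $m\ge3$. For $\delta_0$ we have $2xz=q-4/m^2>1$, so
$$t(\delta_0)\le\frac{y^2}{2xz}<\varepsilon .$$
By (5.2), no root with $e_0\cdot\gamma=-1$ has $t(\gamma)\le\varepsilon$. Thus $e_0$ is good for this plane.

We now move $\Pi$ into this position by an automorphism of $\Lambda$. Let $G=SO_0(V)$ and $\Gamma=G\cap O(\Lambda)$, which is a lattice in $G$. Let $b_s\in G$ multiply $e_0$ by $1/s$, multiply $e_0^*$ by $s$, and fix $W^\perp$. Let $\Pi_0$ be spanned by $\frac12e_0+e_0^*$ and $u_0$. The stabilizer $SO(2)\times SO(19)$ of a positive plane is transitive on null rays. So we can choose $g_0\in G$ with $g_0\Pi_0=\Pi$ and with $g_0e_0$ on any prescribed null ray.

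The action of $G$ on $\Gamma\backslash G$ is mixing [HM]. Hence there are $s_k\to\infty$, elements $h_k\in\Gamma$, and elements $w_k,w_k'\to1$ in $G$, such that
$$h_kg_0=w_kb_{s_k}w_k' .$$
The plane $w_k'\Pi_0$ has an orthonormal basis $p_k',u_k'$ converging to $\frac12e_0+e_0^*,u_0$, with $u_k'\cdot e_0=0$. So $h_k\Pi$ has the orthogonal basis
$$\bar p_k=s_k^{-1}w_kb_{s_k}p_k'\to e_0^*,\qquad\bar u_k=w_kb_{s_k}u_k'\to u_0,$$
with $\bar p_k^2=s_k^{-2}$ and $\bar u_k^2=1$. The projection of $e_0$ to this plane is
$$s_k^2(e_0\cdot\bar p_k)\,\bar p_k+(e_0\cdot\bar u_k)\,\bar u_k .$$
It follows that $m/s_k\to1$ and $e^*\to e_0^*$. The vector $u$ is proportional to $(e_0\cdot\bar p_k)\bar u_k-(e_0\cdot\bar u_k)\bar p_k$, so $u\to u_0$.

Thus, for large $k$, the class $e_0$ is good for $h_k\Pi$. Equivalently, $h_k^{-1}e_0$ is good for $\Pi$. Finally,
$$s_k^{-1}h_k^{-1}e_0=s_k^{-1}g_0\,w_k'^{-1}b_{s_k}^{-1}w_k^{-1}e_0\to g_0e_0 ,$$
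which lies on the prescribed ray. □

Assume now that $N$ is generic and $e$ is good. Let $\delta$ be a root with $e\cdot\delta\le-2$ at which $t$ is least. Rotate $\Omega$ so that $Z(e)>0$. Let $f:N\to\mathbb P^1$ be the $J_0$-holomorphic map with fiber class $e$, and let $\tau$ be the unit tangent 2-vector of its fibers. Let $S$ be the special lagrangian sphere in the class $\delta$, with unit tangent 2-vector $\zeta$. By genericity $Z(\delta)$ is not real, so $\zeta^+\ne\pm\tau^+$.

**Lemma 5.3.** *There is a regular point of $f$ on $S$ at which $\zeta^-\ne\tau^-$.*

*Proof.* Suppose not. At the regular points on $S$,
$$*(\zeta\wedge\tau)=\langle\zeta^+,\tau^+\rangle-\tfrac12\ne0 .$$
So $f|_S$ is a local diffeomorphism there.

We claim that $S$ contains no critical point of $f$. The metric and the minimal surface $S$ are real analytic, and $S$ is totally real for $J_0$. A $J_0$-complex line is determined by its anti-self-dual part. The lines with anti-self-dual part $\zeta^-$ therefore form a real analytic field along all of $S$, and by assumption they lie in the kernel of $df$.

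Near a critical point on $S$, choose holomorphic coordinates $z_1,z_2$ in which this field is spanned by $\partial_2-h\partial_1$. The function $h$ is real analytic on $S$, so it extends holomorphically. The holomorphic function $\partial_2f-h\partial_1f$ vanishes on a totally real surface, and hence identically. The critical set of $f$ is then locally $\{\partial_1f=0\}$, which is not finite. This proves the claim.

So $f|_S$ is a covering of $\mathbb P^1$ by a connected surface, and has degree $\pm1$. But its degree is $e\cdot\delta\le-2$. □

**Proposition 5.4.** *On a generic K3 surface the gap cone is contained in $\{\alpha^2<0\}$, and its closure contains the whole null cone.*

*Proof.* Classes of positive square in $\Lambda$ have calibrated lagrangian representatives by Lemma 5.1(b). Their rays are dense in $\{\alpha^2\ge0\}$ and $\mathcal G$ is open, so the first assertion follows. For the second, by Lemma 5.2 it suffices to show that $e+s\delta\in\mathcal G$ for small $s>0$, with $e$ and $\delta$ as above.

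Put $t=t(\delta)$, and consider the linear function $a=x+tz$ on $V$. We have $a(e)=m$ and $a(\delta)=A(S)$. We claim that $a(\gamma)\le|Z(\gamma)|$ whenever $\gamma\in\Lambda$ and $\gamma^2\ge-2$.

- For roots with $z\le0$ this is clear.
- For roots with $z>0$ it is the minimality of $t$.
- If $\gamma^2\ge0$, then $y^2\ge q$ by (5.1), so $|x+z|\le|Z(\gamma)|$. The claim follows since $a=(1-t)x+t(x+z)$.

By Lemma 5.1(a), every minimal lagrangian therefore satisfies
$$a([\ell])\le A(\ell).\tag{5.3}$$

Let $F$ be the average of the fibers of $f$ with respect to a smooth positive probability measure on $\mathbb P^1$. It is a smooth closed lagrangian current $\xi\,d\mathrm{vol}$ in the class $e$, with $\mathbf M(F)=m$. At regular points of $f$, the 2-vector $\xi$ is a positive multiple of $\tau$. Define a function on $\mathcal P$ by
$$D(\kappa)=\lim_{s\downarrow0}\frac{|\xi+s\kappa|_L-|\xi|_L}{s}.$$
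It is a decreasing limit of continuous functions, and it satisfies the hypotheses of Lemma 2.2. By (2.1), at regular points
$$D(\kappa)=2\max\{\langle\tau^+,\kappa^+\rangle,\ \langle\tau^-,\kappa^-\rangle\}.$$
Thus $D(\zeta)\le1$ on $S$, with strict inequality on an open set by Lemma 5.3. So $D(S)<A(S)$.

Lemma 2.2 gives a smooth closed lagrangian current $T$ in the class $\delta$ with $D(T)<A(S)$. By Theorem 3.1 and dominated convergence, for small $s>0$,
$$\|e+s\delta\|\le\mathbf M(F+sT)=m+sD(T)+o(s)<m+sA(S)=a(e+s\delta).$$
Comparing with (5.3), we see that $e+s\delta\in\mathcal G$. □

## 6. Nonorientable Surfaces

Let $\Sigma_1$ be the genus two surface obtained by identifying opposite sides of the regular hyperbolic octagon with angles $\pi/4$. Let $\Sigma_2$ be a closed hyperbolic surface with large injectivity radius $R$; such surfaces exist by residual finiteness. Let $N=\Sigma_1\times\Sigma_2$ with $\omega=\omega_1-\omega_2$, and let $\beta\in H_2(N;\mathbb Z_2)$ be the class of the first factor.

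**Lemma 6.1.** *For $R$ large, $\beta$ is represented by a lagrangian cycle mod 2 whose area $A_0$ does not depend on $\Sigma_2$.*

*Proof.* A diagonal cuts the octagon into two copies of a pentagon $Q$. Let $\iota_1,\iota_2:Q\to\Sigma_1$ be the two orientation preserving local isometries so obtained, and let $o$ be a vertex of $Q$. All vertices of the octagon are identified, so $\iota_1(o)=\iota_2(o)$. For $R$ large we may also regard $Q$ as a subset of $\Sigma_2$.

The diagonal of $Q\times Q$ is lagrangian. Its boundary lies in the lagrangian torus $\partial Q\times\partial Q$, where it is homologous to $\partial Q\times o+o\times\partial Q$. So there is a lagrangian chain $E$ in $Q\times Q$ with
$$\partial E=\partial Q\times o+o\times\partial Q .$$
Put $c=(\iota_1\times\mathrm{id})_*E+(\iota_2\times\mathrm{id})_*E$. In $\partial c$ the terms coming from $\partial Q\times o$ cancel, and the other two terms are equal. Thus $c$ is a cycle mod 2. It lies in $\Sigma_1\times Q$ and has degree one over $\Sigma_1$, so it represents $\beta$. □

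**Lemma 6.2.** *Every nonzero stationary integral 2-varifold in $N$ with lagrangian tangent planes has area at least $c_0R$, where $c_0>0$ does not depend on $\Sigma_2$.*

*Proof.* Let $\rho$ be the injectivity radius of $\Sigma_1$; we may assume $R\ge\rho$. By monotonicity, each ball of radius $\rho$ centered on the support carries area at least $\pi\rho^2$. We may restrict to one component of the support.

Suppose this component projects into an open ball of radius $R$ in $\Sigma_2$. Let $r$ be the distance to the center of that ball, regarded as a function on $N$. The Hessian of $r^2$ is positive definite on $T\Sigma_2$ and zero on $T\Sigma_1$. The first variation formula for $\nabla r^2$ shows that almost every tangent plane equals $T\Sigma_1$, which is not lagrangian.

Hence the component has diameter at least $R$. It then contains the centers of at least $R/2\rho$ disjoint balls of radius $\rho$. □

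## 7. Main Results

Lemma 2.1, Theorem 3.1 and Corollary 3.4 combine to give the following.

**Theorem 7.1.** *Let $N$ be a closed symplectic $2n$-manifold with a compatible metric, and suppose that $[\omega]$ is a multiple of an integral class. As $\alpha\to\infty$ in the lagrangian homology,*
$$\operatorname{Larea}(\alpha)\sim\inf_T\mathbf M(T)=\sup_\psi\int_\alpha\psi .$$
*Here $T$ ranges over the closed lagrangian currents in the real class of $\alpha$, and $\psi$ over the smooth closed $n$-forms that are at most $1$ on lagrangian planes.*

By the Federer–Fleming compactness theorem, each $\alpha\in\Lambda$ contains an integral current of least mass among those with lagrangian tangent planes. We call it a *lagrangian minimizer*. Its mass is at most $\operatorname{Larea}(\alpha)$. We call a minimizer *regular* if it is parametrized, with the same area, by an immersion of a closed and possibly disconnected manifold. When $n=2$ we allow branch points.

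**Theorem 7.2.** *Let $N$ be one of the following Kähler–Einstein manifolds:*

1. *a product of $n\ge2$ closed hyperbolic surfaces, two of which are incommensurable;*
2. *a Ricci-flat K3 surface with rational Kähler class that is generic in the sense of Section 5.*

*Then the open cone $\mathcal G\subset V$ is not empty, and in the second case it accumulates at every null ray. For each closed cone $\mathcal C\subset\mathcal G\cup\{0\}$ there is $c>0$ such that the following hold for all but finitely many $\alpha\in\Lambda\cap\mathcal C$.*

*(a) Every minimal lagrangian in the class $\alpha$ has area at least $(1+c)\operatorname{Larea}(\alpha)$.*

*(b) No lagrangian minimizer in the class $\alpha$ is regular.*

*In particular, (a) and (b) hold for a positive proportion of the lagrangian homology classes.*

*Proof.* The statements about $\mathcal G$ are Propositions 4.3 and 5.4.

If (a) fails for every $c$, there are distinct $\alpha_k\in\Lambda\cap\mathcal C$ and minimal lagrangians $\ell_k$ in $\alpha_k$ with
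$$A(\ell_k)\le(1+1/k)\operatorname{Larea}(\alpha_k).$$
Theorem 3.1 gives $\|\alpha_k\|\le A(\ell_k)$. By Lemma 2.1 it follows that $A(\ell_k)/\|\alpha_k\|\to1$. A subsequence of $[\ell_k]/A(\ell_k)$ then converges to a unit vector of $\mathcal C$, contrary to the definition of $\mathcal G$.

A regular minimizer is critical for area under lagrangian variations. In a Kähler–Einstein manifold it is then minimal, by [SW, Lemma 8.2]; the proof given there for immersions holds in every dimension. So (b) follows from (a). The last assertion follows by choosing $\mathcal C$ with nonempty interior. □

Lemmas 6.1 and 6.2 give the corresponding statement mod 2.

**Theorem 7.3.** *For every $K>0$ there are a closed Kähler–Einstein surface of negative scalar curvature and a nonzero class $\beta\in H_2(N;\mathbb Z_2)$ with the following property. The class $\beta$ contains a lagrangian cycle of area $A_0$, while every nonzero stationary integral varifold in $N$ with lagrangian tangent planes has area at least $KA_0$. In particular, for $K>1$ no minimal lagrangian surface, orientable or not, minimizes area among the lagrangian cycles in $\beta$.*
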